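# Optimal strong approximation of linearly reinforced empirical processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertoin found the limits of the empirical process of a uniform sample reinforced by Simon's algorithm with parameter $p$. We replace his three limit theorems by one pathwise expansion, valid for every $p\in(0,1)$, every dimension and every underlying law. The unnormalised empirical process equals an explicit Gaussian process, plus $n^p$ times a fixed random function, plus a uniform error $O(n^{p/2}\sqrt{\log\log n})$. For laws with continuous marginals, the second term cannot be removed and the order of the error cannot be improved. This gives the exact Wasserstein rate in all three regimes. The proof rests on a dimension-free coupling theorem for martingales. Without reinforcement, the same proof gives a Komlós–Major–Tusnády approximation with polylogarithmic error in every dimension.

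## 1. Introduction

### 1.1 Setting

Let $P$ be a law on $\mathbb R^d$ with distribution function $F$, and let $X_1,X_2,\dots$ be i.i.d. with law $P$. Fix $p\in[0,1)$. Independently of the $X_j$, define labels recursively. Put $\kappa(1)=1$. For $k\ge2$, put $\kappa(k)=k$ with probability $1-p$; otherwise put $\kappa(k)=\kappa(i)$, with $i$ uniform on $\{1,\dots,k-1\}$. Simon's reinforced sequence is $\hat X_k=X_{\kappa(k)}$. We study
$$S_n(x)=\sum_{k=1}^n\big(\mathbf 1\{\hat X_k\le x\}-F(x)\big),\qquad x\in\mathbb R^d,$$
where $\le$ is the coordinatewise order.

A *$P$-bridge* $G$ is a centred Gaussian process with covariance $F(x\wedge x')-F(x)F(x')$. We write $|f|_\infty$ for the supremum norm and $\|\cdot\|_q$ for the $L^q$ norm. For a random vector or function, $\|\cdot\|_q$ is the $L^q$ norm of its Euclidean or supremum norm. Constants $c$ may change from line to line and depend only on $p$ and $d$.

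### 1.2 Previous results

For $P$ uniform on $[0,1]$, Bertoin [5] proved the following in the Skorokhod topology:

- if $p<1/2$, then $S_n/\sqrt n\Rightarrow G/\sqrt{1-2p}$;
- if $p=1/2$, then $S_n/\sqrt{n\log n}\Rightarrow G$;
- if $p>1/2$, then $n^{-p}S_n$ converges in probability to a discontinuous bridge $B^{(p)}$.

He suggested that a Brownian bridge might reappear at second order when $p>1/2$. Bertenghi [4, Section 3] obtained this second-order weak limit. These results are one-dimensional and give no rates.

More is known for a single test function, that is, for step-reinforced random walks. Assuming only finite variance, Hu and Zhang [12] obtained Brownian approximations with error $o(\sqrt{n\log\log n})$ for $p<1/2$ and $o(\sqrt{n\log n\log\log\log n})$ for $p=1/2$. Hu [11] proved Berry–Esseen bounds. For the elephant random walk, see also [8, 17, 24]. I know of no earlier strong approximation or rate of Gaussian approximation for the process $S_n(\cdot)$.

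For $p=0$, Komlós, Major and Tusnády [15] approximated $S_n$ by a sum of i.i.d. bridges with error $O(\log^2n)$ when $d=1$. For arbitrary $d$ and $P$, the best error I know is $n^{1/3}$ times a power of $\log n$, due to Dedecker, Merlevède and Rio [9]. For the uniform law and a fixed sample size, Tusnády [22] obtained $O(\log^2 n)$ when $d=2$, and Rio [20] obtained a small power of $n$ when $d\ge3$. Beck's lower bound [2] is $(\log n)^{(d-1)/2}$. See [7] for a recent discussion.

### 1.3 New results

Put $a_n=\Gamma(n+p)/\Gamma(n)$. Then $a_{n+1}=(1+p/n)a_n$ and $a_n=n^p(1+O(1/n))$. Given i.i.d. $P$-bridges $G_1,G_2,\dots$, define the Gaussian process
$$K_n=a_n\sum_{k=1}^n G_k/a_k .$$

**Theorem 1 (expansion).** *Let $0<p<1$ and let $P$ be any law on $\mathbb R^d$. On an extension of the probability space there are i.i.d. $P$-bridges $(G_k)$ and a random function $R$ with $\|R\|_2\le c$ such that*
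$$S_n=K_n+n^pR+\mathcal E_n\qquad\text{for all }n,$$
*where*
$$\Big\|\max_{k\le n}|\mathcal E_k|_\infty\Big\|_2\le c\,n^{p/2},\qquad |\mathcal E_n|_\infty=O\big(n^{p/2}\sqrt{\log\log n}\big)\quad\text{a.s.}$$

No independence between $R$ and $(G_k)$ is asserted. If $P$ has continuous marginals, each $K_n$ is continuous. The next theorem shows that no continuous approximation, Gaussian or not, achieves a better order.

**Theorem 2 (optimality).** *Let $0<p<1$ and let $P$ have continuous marginals. There is a random variable $W>0$ such that, almost surely, for all continuous functions $K'_1,K'_2,\dots$ and every function $R'$,*
$$\liminf_{n\to\infty}\frac{|S_n-K_n'|_\infty}{n^p}\ge\frac W2,\qquad 
\limsup_{n\to\infty}\frac{|S_n-K_n'-n^pR'|_\infty}{n^{p/2}\sqrt{\log\log n}}\ge\sqrt{W/2}.$$

Let $\mathcal W(Y,Y')$ be the infimum of $\|Y-Y'\|_2$ over all couplings. This is the quadratic Wasserstein distance for the supremum norm.

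**Theorem 3 (exact rates).** *For every $P$ and every $n\ge2$:*

1. *If $0<p<1/2$, then $\mathcal W\big(S_n/\sqrt n,\ G/\sqrt{1-2p}\big)\le c\,n^{p-1/2}$.*
2. *If $p=1/2$, then $\mathcal W\big(S_n/\sqrt{n\log n},\ G\big)\le c\,(\log n)^{-1/2}$.*
3. *If $1/2<p<1$, then $n^{-p}S_n$ converges uniformly, almost surely, to a limit $B$, and*
$$\mathcal W\big((S_n-n^pB)/\sqrt n,\ G/\sqrt{2p-1}\big)\le c\,n^{(p-1)/2}.$$

*If $P$ has continuous marginals, all three inequalities also hold in reverse, with a positive constant in place of $c$.*

For $P$ uniform on $[0,1]$, Theorem 3 contains Bertoin's theorem, with $B=B^{(p)}$, and Bertenghi's refinement of it.

**Theorem 4 (no reinforcement).** *Let $p=0$ and let $P$ be any law on $\mathbb R^d$. On an extension of the probability space there are i.i.d. $P$-bridges such that, almost surely and in $L^2$,*
$$\max_{k\le n}\big|S_k-(G_1+\dots+G_k)\big|_\infty=O\big((\log n)^{d+9}\big).$$

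I have not optimised the exponent $d+9$. For $d=1$ the result of [15] is stronger.

### 1.4 Method and credit

The main tool is Proposition 6, which couples a vector martingale with a Gaussian random walk. We replace the increments by Gaussian ones, one at a time, and let the Gaussian future absorb each replacement. The cost is expanded in Hermite polynomials and split according to time scale and to the spectrum of the covariance. Each term is then transported along its cheapest tensor factor. In the application, we first spread out the few oldest atoms of the empirical measure. These atoms account for the leading error.

Several ingredients are borrowed. Lindeberg replacement in transport distances appears in [9, 23], and Hermite expansions are used for transport bounds in [6]. Lemma 5 is a directional form of the comparison between Wasserstein distances and negative Sobolev norms; see [18]. The dyadic factorisation of orthants is standard in discrepancy theory [16]. The martingale $S_n/a_n$ and the Yule embedding are standard for this model [3, 5].

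## 2. Tools

We use the following known results. In Sections 2 and 3, constants $c$ are absolute.

**(T1)** (Pinelis [19, Theorem 4.1].) Let $d_i$ be martingale differences in a Euclidean space with $|d_i|\le b$, and let $\mathsf v=\sum_i\mathbb E[|d_i|^2\mid\text{past}]$. For $q\ge2$,
$$\Big\|\max_t\Big|\sum_{i\le t}d_i\Big|\Big\|_q\le c\big(\sqrt q\,\|\mathsf v^{1/2}\|_q+qb\big).$$

**(T2)** (Freedman [10].) If moreover the $d_i$ are real and $b=1$, then for $x,v>0$,
$$\mathbb P\Big(\max_t\Big|\sum_{i\le t}d_i\Big|\ge x,\ \mathsf v\le v\Big)\le 2e^{-x^2/(2v+2x)}\le2e^{-x^2/(4v)}+2e^{-x/4}.$$

**(T3)** (Matrix Chernoff bound, Tropp [21, Theorem 1.1].) Let $Y_j$ be independent positive semidefinite $N\times N$ matrices with $|Y_j|_{\rm op}\le r$ and $\sum_j\mathbb EY_j\preceq\mathrm{Id}$. Then $\mathbb P(|\sum_jY_j|_{\rm op}\ge t)\le Ne^{-t/r}$ for $t\ge e^2$.

**(T4)** (Hermite polynomials; see [13, Chapters 3 and 5].) Let $\gamma$ denote the standard Gaussian measure on a finite-dimensional Euclidean space $\mathcal Z$, and also its density. For a real tensor $\Theta\in\mathcal Z^{\otimes r}$ put, in orthonormal coordinates,
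$$H_r(\Theta)=(-1)^r\gamma^{-1}\sum_{i_1,\dots,i_r}\Theta_{i_1\dots i_r}\,\partial_{i_1}\cdots\partial_{i_r}\gamma .$$
This polynomial depends only on the symmetrisation of $\Theta$. Polynomials of different orders $r$ are orthogonal in $L^2(\gamma)$. With $|\Theta|$ the Hilbert–Schmidt norm and $q\ge2$,
$$\int H_r(\Theta)\,e^{\langle u,z\rangle-|u|^2/2}\,d\gamma(z)=\langle\Theta,u^{\otimes r}\rangle,\qquad 
\|H_r(\Theta)\|_{L^q(\gamma)}\le(q-1)^{r/2}\sqrt{r!}\,|\Theta|.$$

**(T5)** (Superposition principle [1, Theorem 8.2.1].) Let $(\nu_s)_{0\le s\le1}$ be a weakly continuous curve of probability measures on $\mathcal Z$. Suppose that $\partial_s\nu_s+\operatorname{div}(b_s\nu_s)=0$ in distributions, and that $\int_0^1\!\int|b_s|^r\,d\nu_s\,ds<\infty$ for some $r>1$. Then there is a random absolutely continuous path with $Z_s\sim\nu_s$ for all $s$ and $\dot Z_s=b_s(Z_s)$ for almost every $s$.

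**Lemma 5.** *Let $\rho$ be a probability density with respect to $\gamma$. Suppose that $v\in L^2(\gamma;\mathcal Z)$ satisfies*
$$\int f\,(\rho-1)\,d\gamma=\int\langle\nabla f,v\rangle\,d\gamma\qquad\text{for all } f\in C_c^\infty .$$
*Then there is a coupling of $Z_0\sim\gamma$ and $Z_1\sim\rho\gamma$ such that, for every linear form $\ell$ and every $q\ge1$,*
$$\|\ell(Z_1-Z_0)\|_q\le q\,\|\ell(v)\|_{L^q(\gamma)}.$$

*Proof.* Put $\nu_s=(1-s+s\rho)\gamma$ and, for $s<1$, $b_s=v/(1-s+s\rho)$. The hypothesis is the continuity equation. Also $\int|b_s|^{3/2}d\nu_s\le(1-s)^{-1/2}\int|v|^{3/2}d\gamma$, so (T5) applies. By Minkowski's inequality,
$$\|\ell(Z_1-Z_0)\|_q\le\int_0^1\|\ell(b_s)\|_{L^q(\nu_s)}\,ds\le\|\ell(v)\|_{L^q(\gamma)}\int_0^1(1-s)^{1/q-1}ds .$$
The last integral equals $q$. ∎

## 3. A dimension-free coupling for martingales

Let $n=2^J$ with $J\ge1$, and put $L=J+1$. Let $\mathcal H$ be a finite-dimensional Euclidean space, and let $C\succeq0$ be an operator on $\mathcal H$ with $\operatorname{tr}C\le1$.

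Let $\omega=(\omega_0,\dots,\omega_n)$ take finitely many values, and put $\mathcal F_k=\sigma(\omega_0,\dots,\omega_k)$. Let $\xi_1,\dots,\xi_n$ be $\mathcal H$-valued martingale differences for this filtration, with $|\xi_k|\le1$. Write $V_k=\mathbb E[\xi_k\xi_k^*\mid\mathcal F_{k-1}]$.

**Proposition 6.** *Let $q\ge2$ and $D\ge7\sqrt q$. Put*
$$\Sigma=C+\frac{D^2}{n}\mathrm{Id},\qquad A_k=1+|\Sigma^{-1/2}V_k\Sigma^{-1/2}|_{\rm op}.$$
*Assume that, for all $k$ and all deterministic $y\in\mathcal H$,*
$$\|(V_k-C)y\|_q\le \frac D{\sqrt n}\langle y,\Sigma y\rangle^{1/2},\qquad \|A_k\|_q\le A.\tag{1}$$
*Then $\omega$ can be coupled with i.i.d. $N(0,C)$ vectors $g_1,\dots,g_n$, jointly independent of $\omega_0$, so that for all $t\le n$ and all unit vectors $y$,*
$$\Big\|\Big\langle y,\sum_{k\le t}(\xi_k-g_k)\Big\rangle\Big\|_q\le c\big(q^{3/2}L^4D+q^2L^6A\big).\tag{2}$$

*Proof.* **Step 1: hybrid paths.** Each $i\le n$ lies in exactly $L$ dyadic subintervals of $\{1,\dots,n\}$. Each set $\{1,\dots,t\}$ has a partition $\mathcal D(t)$ into at most $L$ such intervals. Take standard Gaussian vectors $\zeta_I$, indexed by the dyadic intervals, and $\zeta'_1,\dots,\zeta'_n$ in $\mathcal H$, independent of each other and of $\omega$. Set
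$$g_i=C^{1/2}\zeta_i',\qquad \eta_t=D\sqrt L\sum_{I\in\mathcal D(t)}\zeta_I,\qquad 
Y^k_t=\sum_{i\le t\wedge k}\xi_i+\sum_{k<i\le t}g_i+\eta_t .$$
For $0\le k\le n$, the path $Y^k$ is a random element of $\mathcal Z=\mathcal H^n$. We shall couple the laws of $Y^{k-1}$ and $Y^k$.

Fix $k$ and condition on an atom of $\mathcal F_{k-1}$. Write $\xi=\xi_k$, $g=g_k$ and $V=V_k$. Expectations in Steps 2–4 are conditional on this atom. For a real function $f$ on $\{1,\dots,n\}$ and $x\in\mathcal H$, let $fx$ be the path $t\mapsto f(t)x$. Put $Ux=\mathbf 1_{[k,n]}x$. Up to a common deterministic translation,
$$Y^{k-1}=Z'+Ug,\qquad Y^k=Z'+U\xi,\qquad\text{where } Z'_t=\sum_{k<i\le t}g_i+\eta_t .$$
The variables $Z'$, $g$ and $\xi$ are independent.

The vector $Z=Z'+Ug$ is a linear image of the standard Gaussian vector $((\zeta_I)_I,(\zeta'_i)_{i\ge k})$. Let $|z|_*$ be the least norm of a preimage of $z$ under this linear map. Taking $\zeta_I=x/(D\sqrt L)$ for every $I\ni i$, and all other coordinates zero, gives
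$$|\mathbf 1_{[i,n]}x|_*\le|x|/D\qquad(1\le i\le n).\tag{3}$$
In particular the map is onto. Hence $|\cdot|_*$ is a Euclidean norm on $\mathcal Z$, and for this norm $Z$ has the standard Gaussian law $\gamma$. We use this Euclidean structure on $\mathcal Z$ and its tensor powers.

**Step 2: splitting $U$ into scales.** For $0\le j\le J$ put
$$f_j(t)=\min\{1,\,2^{-j}(t-k+1)_+\}=2^{-j}\sum_{i=k}^{n\wedge(k+2^j-1)}\mathbf 1_{[i,n]}(t).$$
By (3), $|f_jx|_*\le|x|/D$. If $x$ is in the range of $C$, we may instead take $\zeta'_i=2^{-j}C^{-1/2}x$ for the indices $i$ in this sum. This gives $|f_jx|_*\le2^{-j/2}|C^{-1/2}x|$.

Put $f_{J+1}=0$ and $h_j=f_j-f_{j+1}$. Then
$$\sum_{j=0}^Jh_j=\mathbf 1_{[k,n]},\qquad 0\le h_j(t)\le\mathbf 1\{0\le t-k<2^{j+1}\}.$$

For $0\le s<J$, let $\Pi_s$ be the spectral projection of $C$ for the interval $(2^{-s-1},2^{-s}]$. Let $\Pi_J$ be the one for $[0,2^{-J}]$. A *scale* is a pair $\alpha=(j,s)\in\{0,\dots,J\}^2$, so there are $L^2$ scales. Define
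$$n_\alpha=2^j,\qquad \mu_\alpha=\max\{2^{-s},D^22^{-j}\},\qquad\Pi_\alpha=\Pi_s,\qquad U_\alpha x=h_j\,\Pi_sx .$$
Then $\sum_\alpha U_\alpha=U$, and
$$|U_\alpha x|_*\le3(n_\alpha\mu_\alpha)^{-1/2}|x|,\qquad \Pi_\alpha\Sigma\Pi_\alpha\preceq2\mu_\alpha\mathrm{Id}.\tag{4}$$
To check the first inequality, suppose first that $n_\alpha\mu_\alpha=D^2$; then use $|h_jx|_*\le2|x|/D$. Otherwise $n_\alpha\mu_\alpha=2^{j-s}>1$, so $s<J$ and $|U_\alpha x|_*\le2\cdot2^{-j/2}2^{(s+1)/2}|x|$. The second inequality holds because $2^{-s}+D^2/n\le2\mu_\alpha$.

**Step 3: the density and a vector field.** Put $w=\xi+\mathrm ig$. We extend real linear maps and scalar products complex-(bi)linearly, and use Hermitian norms. Let
$$\Theta_r=\mathbb E\,(Uw)^{\otimes r}.$$
These tensors are real because $w$ and $\bar w$ have the same law. Also $\Theta_0=1$ and $\Theta_1=0$.

Since $\operatorname{tr}C\le1$, we have $\|g\|_u\le\sqrt u$ for $u\ge2$. Therefore
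$$|w|\le1+|g|,\qquad \big\|1+|g|\big\|_{2r}\le 1+\sqrt{2r}\le2\sqrt r\quad(r\ge3).\tag{5}$$
By (3), (5) and $r!\ge(r/e)^r$, we get $|\Theta_r|^2/r!\le(4e/D^2)^r$ for $r\ge3$. So $\rho=\sum_{r\ge0}H_r(\Theta_r)/r!$ converges in $L^2(\gamma)$. For $u\in\mathcal Z$, (T4) gives
$$\int\rho\,e^{\langle u,z\rangle_*-|u|_*^2/2}d\gamma=\mathbb E\,e^{\langle u,Uw\rangle_*}
=\mathbb E\,e^{\langle u,U\xi\rangle_*}\;e^{-\frac12\mathbb E\langle u,Ug\rangle_*^2}
=\mathbb E\,e^{\langle u,Z'+U\xi\rangle_*-|u|_*^2/2}.$$
The last equality uses $\operatorname{Var}\langle u,Z'\rangle_*=|u|_*^2-\mathbb E\langle u,Ug\rangle_*^2$. By uniqueness of Laplace transforms, $\rho\gamma$ is the law of $Z'+U\xi$.

We now change $\Theta_r$ without changing its symmetrisation. Ties below are broken by a fixed rule.

- For $r=2$, substitute $U=\sum_\alpha U_\alpha$ in both factors. Permute the factors of each term so that it reads $\mathbb E[U_\alpha w\otimes U_\beta w]$ with $n_\alpha\mu_\alpha\le n_\beta\mu_\beta$.
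- For $r\ge3$, substitute in the first three factors. Permute these so that each term reads
$$\mathbb E\big[U_\alpha w\otimes U_\beta w\otimes U_\delta w\otimes(Uw)^{\otimes(r-3)}\big],\tag{6}$$
with $n_\alpha^2\mu_\alpha\le\min\{n_\beta^2\mu_\beta,\,n_\delta^2\mu_\delta\}$ and $\mu_\beta\le\mu_\delta$.

The second ordering ensures that
$$n_\beta n_\delta\mu_\delta\ \ge\ n_\beta n_\delta\sqrt{\mu_\beta\mu_\delta}\ \ge\ n_\alpha^2\mu_\alpha.\tag{7}$$
Call the resulting real tensors $\tilde\Theta_r$. A given scale comes first in at most $2L^2$ terms when $r=2$, and in at most $3L^4$ terms when $r\ge3$.

For a linear form $\ell$ on $\mathcal Z$, let $\ell\lrcorner\Theta$ denote the contraction of the first factor of $\Theta$ with $\ell$. Define a vector field $v$ by
$$\ell(v)=\sum_{r\ge2}\frac1{r!}H_{r-1}(\ell\lrcorner\tilde\Theta_r)\qquad\text{for all }\ell.\tag{8}$$
The bounds below show that this series converges in $L^q(\gamma)$ for a spanning set of forms $\ell$. By one integration by parts, its $r$-th term contributes $\int fH_r(\tilde\Theta_r)\,d\gamma/r!$ to $\int\langle\nabla f,v\rangle_*\,d\gamma$. Since $H_r(\tilde\Theta_r)=H_r(\Theta_r)$, the pair $(\rho,v)$ satisfies the hypothesis of Lemma 5.

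**Step 4: the terms of order $r\ge3$.** Fix $t\le n$ and a unit vector $y\in\mathcal H$, and let $\ell(z)=\langle y,z_t\rangle$. Put
$$\chi_{\alpha}=\mathbf 1\{0\le t-k<2n_\alpha\},\qquad \chi(k)=\sum_\alpha\chi_\alpha/n_\alpha .$$
Then $|\ell(U_\alpha x)|\le\chi_\alpha|\langle\Pi_\alpha y,x\rangle|$, and
$$\sum_{k=1}^n\chi(k)\le2L^2.\tag{9}$$

Let $\Lambda$ be a real linear map from $\mathcal H$ to a Euclidean space. We have $|\Lambda w|^2=|\Lambda\xi|^2+|\Lambda g|^2$ and $\mathbb E|\Lambda g|^4\le3(\mathbb E|\Lambda g|^2)^2$. Use (5), with independence for the $\xi$ term and Cauchy–Schwarz for the $g$ term. Since $V+C\preceq A_k\Sigma$, this gives
$$\mathbb E\big[|\Lambda w|^2|w|^{r-2}\big]\le2(4r)^{(r-2)/2}A_k\operatorname{tr}(\Lambda\Sigma\Lambda^*).\tag{10}$$

Contract (6) with $\ell$, and pair the result with a real unit tensor $M\in\mathcal Z^{\otimes(r-1)}$. View $M$ as a map $\mathcal Z\to\mathcal Z^{\otimes(r-2)}$ of Hilbert–Schmidt norm one. By (3) and (4), the absolute value of the pairing is at most
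$$3\chi_\alpha(n_\delta\mu_\delta)^{-1/2}D^{3-r}\;\mathbb E\big[\,|\langle\Pi_\alpha y,w\rangle|\;|MU_\beta w|\;|w|^{r-2}\big].$$
Apply Cauchy–Schwarz and then (10) to each of the two linear maps. By (4):

- for $\Lambda=\langle\Pi_\alpha y,\cdot\rangle$, the trace in (10) is at most $2\mu_\alpha$;
- for $\Lambda=MU_\beta=MU_\beta\Pi_\beta$, it is at most $2\mu_\beta|MU_\beta|_{\rm HS}^2\le18/n_\beta$.

So the pairing is at most
$$36\,\chi_\alpha A_k(4r)^{(r-2)/2}D^{3-r}\Big(\frac{\mu_\alpha}{n_\beta n_\delta\mu_\delta}\Big)^{1/2}.$$
By (7), the last factor is at most $1/n_\alpha$. Summing over the terms (6) gives
$$|\ell\lrcorner\tilde\Theta_r|\le cL^4A_k\,\chi(k)\,(4r)^{(r-2)/2}D^{3-r}.$$
By (T4) and $r!\ge(r/e)^r$, the $L^q(\gamma)$ norms of the terms $r\ge3$ in (8) sum to at most
$$cqL^4A_k\,\chi(k)\sum_{r\ge3}(4eq/D^2)^{(r-3)/2}\le cqL^4A_k\,\chi(k).$$
Here we used $D\ge7\sqrt q$. Therefore
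$$\|\ell(v)\|_{L^q(\gamma)}\le\sqrt q\,|\ell\lrcorner\tilde\Theta_2|+cqL^4A_k\,\chi(k).\tag{11}$$

**Step 5: the term of order two.** For $\alpha=(j,s)$,
$$\ell\lrcorner\,\mathbb E[U_\alpha w\otimes U_\beta w]=h_j(t)\,U_\beta(V_k-C)\Pi_\alpha y .$$
Now take the $L^q$ norm over the atoms of $\mathcal F_{k-1}$. By (1), (4), $n_\alpha\mu_\alpha\le n_\beta\mu_\beta$ and $n_\alpha\le n$, this norm is at most
$$3\chi_\alpha(n_\alpha\mu_\alpha)^{-1/2}\,\frac D{\sqrt n}\,\sqrt{2\mu_\alpha}\le5D\chi_\alpha/n_\alpha .$$
Hence $\|\ell\lrcorner\tilde\Theta_2\|_q\le10L^2D\,\chi(k)$.

**Step 6: gluing.** Apply Lemma 5 on each atom of $\mathcal F_{k-1}$. This gives a coupling of $(\omega_0,Y^{k-1})$ and $(\omega_0,Y^k)$ in which the first coordinates agree. The coupling does not depend on $t$ or $y$. By (11) and Step 5,
$$\|\langle y,Y^k_t-Y^{k-1}_t\rangle\|_q\le c\big(q^{3/2}L^2D+q^2L^4A\big)\chi(k).$$

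Glue these $n$ couplings into a Markov chain. At one end, sample $((g_i),\eta')$ from the conditional law of $((g_i),\eta)$ given $(\omega_0,Y^0)$. At the other end, sample $(\omega,\eta'')$ from the conditional law of $(\omega,\eta)$ given $(\omega_0,Y^n)$. Then $\omega$ has its original law, and $(g_i)$ is i.i.d. $N(0,C)$ and independent of $\omega_0$. Moreover
$$\sum_{i\le t}(\xi_i-g_i)=Y^n_t-Y^0_t+\eta'_t-\eta''_t .$$
Now (2) follows from the triangle inequality, (9) and $\|\langle y,\eta_t\rangle\|_q\le DL\sqrt q$. ∎

## 4. Coupling the reinforced process

### 4.1 Preliminaries

For the upper bounds we may assume that $P$ lives on $(0,1]^d$ and has uniform marginals. Indeed, let $F_i$ be the marginal distribution functions. By Sklar's theorem, after extending the space, we can write $X_j=(F_i^{-1}(X'_{j,i}))_{i\le d}$, where the $X_j'$ are i.i.d. with uniform marginals and independent of $\kappa$. Then $X_j\le x$ if and only if $X'_j\le(F_i(x_i))_i$. Composition with $x\mapsto(F_i(x_i))_i$ carries the empirical process and the bridges of $X'$ to those of $X$, and does not increase supremum norms.

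With uniform marginals, $\mathbb E(G(x)-G(x'))^2\le d\,|x-x'|_\infty$. By Kolmogorov's criterion, $G$ is $\frac14$-Hölder on $[0,1]^d$, and its Hölder constant satisfies $\|\mathrm{Hol}(G)\|_2\le c$. In particular $\|G\|_2\le c$.

Let $\mathcal A_k=\sigma(\kappa(i),X_i:i\le k)$ and $N_j(k)=\#\{i\le k:\kappa(i)=j\}$. For $j<k$,
$$\pi_{j,k}:=\mathbb P(\kappa(k)=j\mid\mathcal A_{k-1})=\frac{pN_j(k-1)}{k-1},\qquad \sum_{j<k}\pi_{j,k}=p .$$

**Lemma 7.** *The sequence $(N_j(k)/a_k)_{k\ge j}$ is a martingale. Its supremum $W_j^*$ satisfies $\|W_j^*\|_u\le c\,u\,j^{-p}$ for all integers $u\ge2$.*

*Proof.* Write $N^{(u)}=N(N+1)\cdots(N+u-1)$. For $k\ge j$, the count $N_j(k)$ increases by one with conditional probability $pN_j(k)/k$. Hence, for every integer $u\ge1$,
$$\mathbb E[N_j(k+1)^{(u)}\mid\mathcal A_k]=(1+pu/k)\,N_j(k)^{(u)}.$$
The case $u=1$ is the martingale property. Since $N_j(j)\le1$ and $1+pu/k\le(1+p/k)^u$, we get $\mathbb EN_j(k)^u\le u!\,(a_k/a_j)^u$. Doob's inequality gives $\|W_j^*\|_u\le2u/a_j$. ∎

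Put $\Delta_1=S_1$ and, for $k\ge2$,
$$\Delta_k(x)=\mathbf 1\{\hat X_k\le x\}-F(x)-\sum_{j<k}\pi_{j,k}\big(\mathbf 1\{X_j\le x\}-F(x)\big).$$
This is an indicator minus its conditional expectation, so $|\Delta_k|_\infty\le1$. Also $S_k=(1+\frac p{k-1})S_{k-1}+\Delta_k$, and therefore
$$S_n=a_n\sum_{k\le n}\Delta_k/a_k.\tag{12}$$

**Proposition 8.** *Let $0<p<1$. On an extension of the probability space there are i.i.d. $P$-bridges $G_k$ such that $T_n=\sum_{k\le n}(\Delta_k-G_k)$ and $T_n^*=\max_{k\le n}|T_k|_\infty$ satisfy*
$$\|T_n^*\|_2\le c\,n^{p/2},\qquad T_n^*=O\big(n^{p/2}\sqrt{\log\log n}\big)\quad\text{a.s.}$$

### 4.2 Proof of Proposition 8

We work on the blocks $n<k\le2n$, where $n=2^J$ and $J\ge1$. For each block set
$$q=L=J+1,\qquad m=\big\lfloor n^{(1-p)/(6d+8)}\big\rfloor,\qquad\theta=m^{-6d-5},\qquad\tau=(n/m)^{p/2}.$$

**Step 1: encoding orthants.** Partition $(0,1]^d$ into half-open *fine cubes* of side $n^{-4}$, and let $\mathcal X$ be the set of their vertices. Consider all boxes $I$ that are products of dyadic intervals $(u,v]\subset(0,1]$ of length at least $n^{-4}$. There are at most $(2n^4)^d$ boxes, and each point lies in exactly $b=(4J+1)^d$ of them. Let $\mathcal H$ be the Euclidean space with coordinates indexed by the boxes, and put
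$$\phi(z)=\frac1{4\sqrt b}\big(\mathbf 1\{z\in I\}-P(I)\big)_I,\qquad C=\int\phi\phi^*\,dP .$$
Then $|\phi|\le\frac12$, $\int\phi\,dP=0$ and $\operatorname{tr}C\le\frac14$.

For $x\in\mathcal X$, the orthant $(0,x]$ is a disjoint union of at most $b$ boxes. So there is $y_x\in\mathcal H$ with
$$\mathbf 1\{z\le x\}-F(x)=\langle y_x,\phi(z)\rangle\ \text{ for all }z,\qquad|y_x|\le4b\le cL^d.\tag{13}$$

**Step 2: spreading out the old atoms.** Also partition $(0,1]^d$ into *coarse cubes* of side $m^{-6}$. Call a coarse cube $Q$ *heavy* if $P(Q)\ge\theta$. Let $Q_j$ be the coarse cube containing $X_j$, and define
$$\psi_j=\begin{cases}\phi(X_j)&\text{if }j>m,\\ P(Q_j)^{-1}\int_{Q_j}\phi\,dP&\text{if $j\le m$ and $Q_j$ is heavy},\\0&\text{otherwise.}\end{cases}$$
Always $|\psi_j|\le\frac12$. By Cauchy–Schwarz,
$$\psi_j\psi_j^*\preceq\theta^{-1}C\qquad(j\le m).\tag{14}$$

The *record* at time $i$ consists of $\kappa(i)$ and the fine and coarse cubes containing $\hat X_i$. It takes finitely many values and determines $\psi_{\kappa(i)}$. The conditional law of the record at time $k$ given $\mathcal A_{k-1}$ depends only on the earlier records.

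We shall apply Proposition 6 with $\omega_0$ the list of records up to time $n$, with $\omega_i$ the record at time $n+i$, and with the martingale differences
$$\xi_k=\psi_{\kappa(k)}-\bar\psi_k,\qquad\bar\psi_k=\sum_{j<k}\pi_{j,k}\psi_j\qquad(n<k\le2n).$$
They satisfy $|\xi_k|\le1$. Writing $\pi_j=\pi_{j,k}$, their conditional covariances satisfy
$$V_k-C=\sum_{j<k}\pi_j(\psi_j\psi_j^*-C)-\bar\psi_k\bar\psi_k^*.\tag{15}$$

**Step 3: checking (1).** Let $\pi^\circ=\sum_{j\le m}\pi_j$ and $\pi^*=\max_{m<j<k}\pi_j$. We have $\pi_j\le a_{2n}W_j^*/n$ and $(2n)^{1/q}=2$. So Lemma 7 gives
$$\|\pi^\circ\|_q\le cq\,m\,n^{p-1},\qquad\|\pi^*\|_q\le\Big(\sum_{m<j<k}\|\pi_j\|_q^q\Big)^{1/q}\le cq\,\tau^2/n.\tag{16}$$

Fix $y\in\mathcal H$ and put $\sigma^2=\langle y,Cy\rangle$. By (15),
$$|(V_k-C)y|\le\Big|\sum_j\pi_j\big(\psi_j\langle\psi_j,y\rangle-Cy\big)\Big|+\Big|\sum_j\pi_j\langle\psi_j,y\rangle\Big|.$$
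By (14) and $|Cy|\le\sigma$, the indices $j\le m$ contribute at most $3\theta^{-1/2}\pi^\circ\sigma$. Our choice of $m$ gives
$$m\theta^{-1/2}=m^{3d+7/2}\le n^{(1-p)/2}m^{-p/2}.$$
So this contribution has $L^q$ norm at most $cq\tau\sigma/\sqrt n$.

For the indices $j>m$, condition on the whole sequence $\kappa$. In each of the two sums, the summands are then independent and centred. They are bounded by $\pi_j|y|$ and have second moments at most $\pi_j^2\sigma^2$. Since $\sum_{j>m}\pi_j^2\le\pi^*$, (T1) bounds the conditional $L^q$ norm by $c(\sqrt{q\pi^*}\,\sigma+q\pi^*|y|)$. Using (16), we conclude that
$$\|(V_k-C)y\|_q\le c\Big(\frac{q\tau\sigma}{\sqrt n}+\frac{q^2\tau^2|y|}{n}\Big).$$
Thus the first condition in (1) holds with $D=c_0q\tau$, for a sufficiently large constant $c_0\ge7$.

For the second condition, (14) and (15) give
$$V_k\preceq(1+\theta^{-1}\pi^\circ)\,C+\sum_{j>m}\pi_j\psi_j\psi_j^*.$$
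By (16), $\|\theta^{-1}\pi^\circ\|_q\le cq\,m^{6d+6}n^{p-1}\le cq$. Given $\kappa$, the matrices $\pi_j\Sigma^{-1/2}\psi_j\psi_j^*\Sigma^{-1/2}$ with $j>m$ satisfy the hypotheses of (T3) with $r=n\pi^*/D^2$. So the operator norm of their sum has conditional $L^q$ norm at most $e^2+r(\log\dim\mathcal H+q)$. Here $\log\dim\mathcal H\le cq$, and $\|r\|_q\le c/q$ by (16). Thus the second condition holds with $A=cq$.

**Step 4: constructing the bridges.** Proposition 6 supplies Gaussian vectors $g_k$ for $n<k\le2n$. By (13), $(\langle y_x,g_k\rangle)_{x\in\mathcal X}$ is a $P$-bridge restricted to $\mathcal X$. Extend it to a $P$-bridge $G_k$ by sampling from the conditional law given these values, independently for each $k$.

We can realise $(G_k)_{n<k\le2n}$ as a measurable function of the records up to time $2n$ and of a new independent uniform variable $\upsilon_n$. These bridges are i.i.d. and jointly independent of $\omega_0$. The conditional law of the records given $\mathcal A_n\vee\sigma(\upsilon_{n'}:n'<n)$ depends only on $\omega_0$. So the bridges of this block are independent of that σ-field, with respect to which all earlier blocks are measurable. Taking $G_1,G_2$ to be bridges independent of each other and of everything else, we obtain an i.i.d. sequence $(G_k)_{k\ge1}$.

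Put
$$\Phi_n=\max_{n<t\le2n}\ \max_{x\in\mathcal X}\Big|\sum_{n<k\le t}\big(\langle y_x,\xi_k\rangle-G_k(x)\big)\Big|.$$
This is a maximum of $n(n^4+1)^d\le c^q$ variables. So (2) and (13) give
$$\|\Phi_n\|_q\le cL^d\big(q^{3/2}L^4D+q^2L^6A\big).\tag{17}$$
The right side is at most $cL^{d+9}m^{-p/2}n^{p/2}$, and $m$ grows like a positive power of $n$. Hence $\|\Phi_n\|_2\le cn^{p/2}$. By Markov's inequality and Borel–Cantelli, also $\Phi_n=O(n^{p/2})$ a.s. along $n=2^J$.

**Step 5: restoring the old atoms.** For $x\in\mathcal X$ and $n<t\le2n$, (13) gives
$$\sum_{n<k\le t}\big(\Delta_k(x)-\langle y_x,\xi_k\rangle\big)=\sum_{j\le m}M_j(t)\,e_j(x),\tag{18}$$
where
$$M_j(t)=\sum_{n<k\le t}\big(\mathbf 1\{\kappa(k)=j\}-\pi_{j,k}\big),\qquad e_j(x)=\langle y_x,\phi(X_j)-\psi_j\rangle .$$
Always $|e_j(x)|\le1$. If $Q_j$ is heavy, then
$$e_j(x)=\mathbf 1\{X_j\le x\}-P\big((0,x]\mid Q_j\big).$$
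This vanishes unless, for some $i$, the coordinate $x_i$ lies in the $i$-th side of $Q_j$.

Let $\Omega_n$ be the event that one of $Q_1,\dots,Q_m$ is not heavy, or that two of them have the same $i$-th side for some $i$. Then
$$\mathbb P(\Omega_n)\le m\cdot m^{6d}\theta+d\,m^2m^{-6}=(d+1)m^{-4}.$$
Outside $\Omega_n$, for each $x$, at most $d$ of the numbers $e_j(x)$ are nonzero. So (18) is bounded in absolute value by
$$\Psi_n=(d+m\mathbf 1_{\Omega_n})M_n^*,\qquad\text{where } M_n^*=\max_{j\le m}\max_{n<t\le2n}|M_j(t)|.$$

The martingale $M_j$ has increments bounded by one. Its predictable variation is at most $\sum_{n<k\le 2n}\pi_{j,k}\le a_{2n}W_j^*$. Fix an integer $u>\max\{4,2/p\}$. By (T1) and Lemma 7,
$$\mathbb E(M_n^*)^u\le c\sum_{j\le m}(n/j)^{pu/2}\le c\,n^{pu/2}.$$
Since $\|m\mathbf 1_{\Omega_n}\|_4\le c$, Hölder's inequality gives $\|\Psi_n\|_2\le cn^{p/2}$.

For the almost sure bound, put $W^*=\sup_jj^{p/2}W_j^*$. This is finite a.s., because $\mathbb E(W^*)^u\le c\sum_jj^{-pu/2}<\infty$. Fix an integer $h\ge1$. For $J\ge2$ let $z_n=(8h\,a_{2n}\log J)^{1/2}$. Applying (T2) to $M_j$ with $v=h\,a_{2n}j^{-p/2}$ gives
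$$\mathbb P(M_n^*\ge z_n,\ W^*\le h)\le2\sum_{j\ge1}J^{-2j^{p/2}}+2me^{-z_n/4}\le cJ^{-2}+2me^{-z_n/4}.$$
This is summable in $J$, and so is $\mathbb P(\Omega_n)$. Since $h$ is arbitrary, $\Psi_n=O(n^{p/2}\sqrt{\log\log n})$ a.s. along $n=2^J$.

**Step 6: leaving the grid.** Let $\Omega'_n$ be the event that, for some $i$, two of $X_1,\dots,X_{2n}$ have their $i$-th coordinates in the same interval of the fine partition. Then $\mathbb P(\Omega_n')\le2d\,n^{-2}$.

Outside $\Omega'_n$, any $x\in[0,1]^d$ can be rounded to a point $x'\in\mathcal X$ without changing any of the indicators $\mathbf 1\{X_j\le x\}$, $j\le2n$. To do so, round $x_i$ down if its interval contains a sample coordinate larger than $x_i$, and up otherwise. Then $|x-x'|_\infty\le n^{-4}$ and $|\Delta_k(x)-\Delta_k(x')|\le dn^{-4}$. On $\Omega'_n$, round to a nearest grid point and use $|\Delta_k|_\infty\le1$. In both cases $|G_k(x)-G_k(x')|\le\mathrm{Hol}(G_k)/n$. Therefore
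$$\max_{n<t\le2n}|T_t-T_n|_\infty\le\Phi_n+\Psi_n+d+2n\mathbf 1_{\Omega'_n}+\frac1n\sum_{n<k\le2n}\mathrm{Hol}(G_k).\tag{19}$$
The last three terms are bounded in $L^2$. They are also bounded a.s., by Borel–Cantelli and the law of large numbers. Summing (19) over the dyadic blocks proves Proposition 8. ∎

### 4.3 Proof of Theorem 1

We have $1/a_k-1/a_{k+1}=p/(ka_{k+1})$. So (12) and summation by parts give
$$S_n-K_n=T_n+a_n\sum_{k<n}\frac{p\,T_k}{k\,a_{k+1}}.$$
Define $R=\sum_{k\ge1}pT_k/(ka_{k+1})$. By Proposition 8, this series converges in supremum norm, a.s. and in $L^2$, and $\|R\|_2\le c$. Then
$$\mathcal E_n=T_n-a_n\sum_{k\ge n}\frac{p\,T_k}{k\,a_{k+1}}+(a_n-n^p)R .$$
Consequently
$$\max_{n\le t\le2n}|\mathcal E_t|_\infty\le T^*_{2n}+c\,n^p\sum_{k\ge n}k^{-1-p}\,T_k^*+c\,|R|_\infty .$$
By Proposition 8, the right side has $L^2$ norm at most $cn^{p/2}$ and is $O(n^{p/2}\sqrt{\log\log n})$ a.s. Summing over dyadic blocks gives the bound on $\max_{k\le n}|\mathcal E_k|_\infty$. ∎

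### 4.4 Proof of Theorem 4

Repeat Section 4.2 with $p=0$, without coarse cubes, and with $\psi_j=\phi(X_j)$ for all $j$. Now $V_k=C$, so (1) holds with $q=L$, $D=7\sqrt L$ and $A=2$. Step 5 is not needed, and (19) holds with $\Psi_n=0$.

By (17), $\|\Phi_n\|_L\le cL^{d+8}$. Markov's inequality gives $\mathbb P(\Phi_n>2cL^{d+8})\le2^{-L}$, which is summable in $J$. So each dyadic block contributes $O(L^{d+8})$ in (19), a.s. and in $L^2$. There are $O(\log n)$ blocks up to time $n$, and $S_n=\sum_{k\le n}\Delta_k$. ∎

## 5. Optimality and exact rates

We return to a general law $P$ on $\mathbb R^d$. The lower bounds come from the jump of $S_n$ at the first observation. Let $\mathbf e$ be the first basis vector, and put
$$\mathcal Jf=f(X_1)-\lim_{\varepsilon\downarrow0}f(X_1-\varepsilon\mathbf e)$$
whenever the limit exists. This functional is linear, vanishes on continuous functions, satisfies $|\mathcal Jf|\le2|f|_\infty$, and passes to uniform limits. If $P$ has continuous marginals, then $F$ is continuous and the $X_j$ have distinct first coordinates a.s. In that case, almost surely,
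$$\mathcal JS_n=N_1(n)\quad\text{for all }n.\tag{20}$$
By Lemma 7, $N_1(n)/a_n$ converges a.s. and in $L^2$ to a limit $W$.

**Lemma 9.** *Let $0<p<1$. Almost surely, $W>0$ and*
$$\limsup_{n\to\infty}\frac{|N_1(n)-n^pW|}{\sqrt{n^p\log\log n}}=\sqrt{2W}.$$
*Moreover, $\|N_1(n)-n^pW\|_2\ge c'n^{p/2}$ for some $c'=c'(p)>0$.*

*Proof.* We use Kendall's representation [14]. A Yule process of rate $\lambda$ started from one individual can be written as $1+\mathcal N(\Xi\,(e^{\lambda t}-1))$, where $\Xi$ is standard exponential and $\mathcal N$ is an independent unit Poisson process. By the law of the iterated logarithm for $\mathcal N$, such a process $Y^{(\lambda)}$ satisfies
$$\limsup_{t\to\infty}\frac{|Y^{(\lambda)}_t-\Xi e^{\lambda t}|}{\sqrt{2\,\Xi e^{\lambda t}\log t}}=1\quad\text{a.s.}\tag{21}$$

Let $Y$ be a Yule process of rate one, independent of $\kappa$. Then $N_1(Y_t)$ jumps at rate $Y_t\cdot pN_1(Y_t)/Y_t$, so it is a Yule process of rate $p$. Let $\Xi_1$ and $\Xi_p$ be the exponential variables associated with $Y$ and $N_1(Y)$. Then $W=\Xi_p/\Xi_1^p>0$. By (21) for $Y$, and since $p-\frac12<\frac p2$,
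$$WY_t^p=\Xi_pe^{pt}\big(1+O(e^{-t/2}\sqrt{\log t})\big)=\Xi_pe^{pt}+o(e^{pt/2}).$$
Now apply (21) to $N_1(Y)$. The first claim follows, because $Y$ visits every positive integer and $\log\log Y_t\sim\log t$.

For the second claim, $N_1(n)/a_n=\mathbb E[W\mid\mathcal A_n]$ is the best $\mathcal A_n$-measurable predictor of $W$ in $L^2$. Hence
$$\|W-n^{-p}N_1(n)\|_2^2\ge\|W-N_1(n)/a_n\|_2^2=\sum_{k>n}a_k^{-2}\,\mathbb E[\pi_{1,k}(1-\pi_{1,k})].$$
Here $\pi_{1,k}\le p$ and $\mathbb E\pi_{1,k}=pa_{k-1}/((k-1)a_1)$. So the sum is at least a positive multiple of $n^{-p}$. ∎

### Proof of Theorem 2

By (20), $2|S_n-K_n'|_\infty\ge N_1(n)$, which gives the first bound.

For the second, we may assume that the upper limit is finite. Then $n^{-p}(S_n-K'_n)\to R'$ uniformly, so $\mathcal JR'$ exists and equals $W$. Therefore
$$2|S_n-K'_n-n^pR'|_\infty\ge|N_1(n)-n^pW|,$$
and Lemma 9 applies. ∎

### Proof of Theorem 3

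Suppose first that $p\le1/2$. Put $s_n^2=a_n^2\sum_{k\le n}a_k^{-2}$, so that $K_n/s_n$ is a $P$-bridge. From $a_k=k^p(1+O(1/k))$ we get
$$s_n^2=\frac n{1-2p}+O(n^{2p})\quad(p<\tfrac12),\qquad s_n^2=n\log n+O(n)\quad(p=\tfrac12).$$
So $s_n$ differs from $\sqrt{n/(1-2p)}$, respectively $\sqrt{n\log n}$, by $O(n^p)$. Theorem 1 gives $\|S_n-K_n\|_2\le cn^p$. Taking $G=K_n/s_n$ proves the upper bounds in parts 1 and 2.

Now let $p>1/2$. A finite sum $\sum G_k/a_k$ has the law of $(\sum a_k^{-2})^{1/2}G$, and $\sum_{k\ge1}a_k^{-2}<\infty$. So $\tilde G=\sum_{k\ge1}G_k/a_k$ converges in supremum norm in $L^2$. It also converges a.s., by the Itô–Nisio theorem applied in $C([0,1]^d)$ after the reduction of Section 4.1. Put $B=R+\tilde G$. Theorem 1 shows that $n^{-p}S_n\to B$ uniformly a.s., and that
$$S_n-n^pB=-a_n\sum_{k>n}G_k/a_k+(a_n-n^p)\tilde G+\mathcal E_n .$$
The first term on the right is a $P$-bridge multiplied by
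$$\Big(a_n^2\sum_{k>n}a_k^{-2}\Big)^{1/2}=\Big(\frac n{2p-1}+O(1)\Big)^{1/2}.$$
The other two terms have $L^2$ norm $O(n^{p/2})$. This proves the upper bound in part 3.

Finally, suppose that $P$ has continuous marginals, so that $G$ is continuous. Under any coupling and for any constant $\lambda$, (20) gives
$$2\|S_n-\lambda G\|_2\ge\mathbb EN_1(n)=a_n/a_1 .$$
This proves the lower bounds in parts 1 and 2. For $p>1/2$ we have $\mathcal JB=W$, so Lemma 9 gives
$$2\|S_n-n^pB-\lambda G\|_2\ge\|N_1(n)-n^pW\|_2\ge c'n^{p/2}.$$
This proves the lower bound in part 3. ∎
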